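\documentclass{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\pdisc}{pdisc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\flag}{flag}

\begin{document}
\title{Sharp Lower Bounds for the Discrepancy of Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given $n$ points and a convex body $B$ in $\R^d$, we want to color the points red and blue so that every translated and dilated copy of $B$ contains nearly equally many points of each color. The smallest imbalance that can be guaranteed is the combinatorial discrepancy. Nikolov bounded it by $O(\log^{d-1/2}n)$ when $B$ is a polytope, and recent work of Wei, Wengiel and Lei shows that this order is correct for polytopes.

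We prove lower bounds for all convex bodies. The discrepancy is always at least $c_d\log^{d-1/2}n$, and it has this order only if $B$ is a polytope. For polytopes we strengthen the lower bound by a factor equal to the number of flags of $B$. If $B$ has a point of positive curvature, then the discrepancy is at least $c_dn^{1/2-1/(2d)}\sqrt{\log n}$. This is tight for Euclidean balls and for all such bodies in the plane. In particular, the discrepancy of discs is $\Theta(n^{1/4}\sqrt{\log n})$.

We give applications to $\eps$-approximations and to differential privacy.
\end{abstract}

\section{Introduction}

Let $\FF$ be a family of subsets of $\R^d$, $d\ge2$. For a finite set $P$ we write $\FF(P):=\{F\cap P:F\in\FF\}$. The combinatorial discrepancy of $\FF$ is
\[
\disc(n,\FF):=\max_{|P|\le n}\ \min_{\chi\colon P\to\{-1,1\}}\ \max_{F\in\FF(P)}\Bigl|\sum_{p\in F}\chi(p)\Bigr|.
\]
See~\cite{Mat10} for background. A \emph{partial coloring} is a map $\chi\colon P\to[-1,1]$ with $|\chi|=1$ on at least half of $P$. Minimizing over partial colorings instead defines $\pdisc(n,\FF)\le\disc(n,\FF)$.

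We study the family $\TT_B:=\{x+tB:x\in\R^d,\ t>0\}$ of homothets of a convex body $B$, that is, of a compact convex set with non-empty interior. Both discrepancies of $\TT_B$ are at least $1$ and are affine invariants of $B$. Requiring $|P|=n$ would not change $\disc(n,\TT_B)$, since we can add distant points to $P$.

When $B$ is a cube, estimating $\disc(n,\TT_B)$ is Tusn\'ady's problem. Nikolov~\cite{Nik17} proved that $\disc(n,\TT_B)=O_{d,B}(\log^{d-1/2}n)$ for every polytope. He also proved a lower bound of $\Omega_{d,B}(\log^{d-1}n)$ for generic polytopes, extending the bound of~\cite{MNT20} for boxes. The upper bound is now known to be tight for boxes. This was shown by Wei~\cite{Wei26} for $d=2$, by Wengiel~\cite{Wen26} for $d\ge3$, and concurrently by Lei~\cite{Lei26} for all $d\ge2$. Wengiel also transferred the lower bound to all polytopes, with a constant depending only on $d$, and so confirmed two conjectures from~\cite{Nik17}.

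Our first result removes the assumption that $B$ is a polytope. It also shows that Nikolov's upper bound characterizes polytopes.

\begin{theorem}\label{thm:all}
For every convex body $B\subset\R^d$ and every $n\ge2$,
\[
\disc(n,\TT_B)\ge\pdisc(n,\TT_B)\ge c_d\log^{d-1/2}n .
\]
If $B$ is not a polytope, then $\pdisc(n,\TT_B)/\log^{d-1/2}n\to\infty$.
\end{theorem}

The theorem contains the lower bound for Tusn\'ady's problem, which our proof does not use.

At the other extreme are curved bodies. We say that $B$ has a \emph{point of positive curvature} if some affine image of $B$ coincides near the origin with $\{(b',b_d):b_d\ge\varphi(b')\}$, where $\varphi(b')=\|b'\|_2^2+o(\|b'\|_2^2)$. Every body with a $C^2$ boundary has such a point.

\begin{theorem}\label{thm:curved}
If $B\subset\R^d$ has a point of positive curvature, then for every $n\ge2$,
\[
\disc(n,\TT_B)\ge\pdisc(n,\TT_B)\ge c_d\,n^{1/2-1/(2d)}\sqrt{\log n}.
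\]
This is tight up to a constant depending on $d$ if $B$ is a Euclidean ball, and for every such $B$ if $d=2$.
\end{theorem}

The upper bound is due to Matou\v{s}ek, Welzl and Wernisch~\cite{MWW93}. The lower bound known for balls was $\Omega_d(n^{1/2-1/(2d)})$~\cite{Ale91}, and to our knowledge it was open, even for discs, whether the logarithmic factor is needed. It is needed for certain non-geometric set systems~\cite{Mat97,ARS99}. It is not needed for halfspaces or for balls of a fixed radius~\cite{Mat95}, nor for triangles~\cite{Smi26}. In particular, Theorem~\ref{thm:curved} is false without dilations. In the plane we now have
\[
c\log^{3/2}n\le\disc(n,\TT_B)\le Cn^{1/4}\sqrt{\log n}
\]
for every convex body, and the square and the disc attain the two ends.

Our last result concerns the dependence on the polytope. A \emph{flag} of a polytope $B$ is a chain $F_0\subset\dots\subset F_{d-1}$ of faces with $\dim F_i=i$. We write $\flag(B)$ for the number of flags.

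\begin{theorem}\label{thm:poly}
Let $B\subset\R^d$ be a convex polytope with non-empty interior, and let $k=\flag(B)$. For all $n\ge n_0(B)$,
\[
c_d\,k\log^{d-1/2}n\le\pdisc(n,\TT_B)\le\disc(n,\TT_B)\le C_d\,k^{3/2}\log^{d-1/2}n .
\]
Moreover, $\pdisc(n,\TT_B)\le C_d\,(k\log k)\log^{d-1/2}n$, and the factor $\log k$ can be omitted if $d=2$.
\end{theorem}

The lower bound improves that of~\cite{Wen26} by the factor $k$. The upper bound on $\disc$ is Nikolov's argument with the constants made explicit. For partial colorings the dependence on $B$ is thus determined exactly in the plane, and up to a factor $\log k$ in general. For full colorings we were not able to close the gap of $\sqrt k$.

\section{Applications}

Both applications use the fact that our lower bounds hold for partial colorings.

\subsection{Geometric Discrepancy and Approximations}

A non-empty set $A\subseteq P$ is an \emph{$\eps$-approximation} of $P$ if the fractions of $A$ and of $P$ that lie in $F$ differ by at most $\eps$ for all $F\in\FF$. Let $m(\eps)$ be the least $m$ such that every finite subset of $\R^d$ has an $\eps$-approximation for balls with at most $m$ points.

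\begin{corollary}
For $0<\eps\le1/2$ we have $m(\eps)=\Theta_d\bigl(\eps^{-2d/(d+1)}\log^{d/(d+1)}(1/\eps)\bigr)$.
\end{corollary}
\begin{proof}
The upper bound is in~\cite{MWW93}. Let $\FF$ be the family of balls, $m=m(\eps)$, and $|P|\ge4m$. As long as more than $|P|/4$ points remain, remove an $\eps$-approximation $A_j$ of the remaining set, with $|A_j|\le m$. If a removal leaves more than $|P|/4$ points, it changes the fraction of remaining points in any ball by at most $4\eps|A_j|/|P|$. Hence every $A_j$ is a $5\eps$-approximation of $P$.

Choose $\chi_j\in[-1,1]$, all but one equal to $\pm1$, with $\sum_j\chi_j|A_j|=0$. Giving $A_j$ the color $\chi_j$ and the remaining points the color $0$ yields a partial coloring of discrepancy at most $5\eps|P|$. So $\pdisc(n,\FF)\le\max\{\pdisc(4m,\FF),5\eps n\}$. For $n$ a large constant multiple of $m$, Theorem~\ref{thm:curved} gives $\pdisc(n,\FF)>\pdisc(4m,\FF)$, and therefore $\eps\ge c_dm^{-1/2-1/(2d)}\sqrt{\log2m}$.
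\end{proof}

The corresponding factor $\sqrt{\log n}$ also separates the classical bounds for the Lebesgue-measure discrepancy of balls~\cite{Mat10}. We do not decide that question. Theorem~\ref{thm:curved} only shows that the factor cannot be removed by improving the worst-case combinatorial bound.

\subsection{Differential Privacy}

Here a database is a set $X\subseteq P$, and a randomized mechanism must output estimates of $|X\cap F|$ for all $F\in\FF(P)$. Its error is the maximum over $X$ of the expected largest deviation. It is $(\eps,\delta)$-differentially private if adding or removing one point of $X$ changes any output probability $\pi$ to at most $e^\eps\pi+\delta$. We use the reconstruction argument of Muthukrishnan and Nikolov~\cite{MN12}.

\begin{corollary}
For every convex body $B$ there is a set $P$ of at most $n$ points on which every $(1,0.1)$-differentially private mechanism for $\TT_B(P)$ has error at least $\pdisc(n,\TT_B)/120$.
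\end{corollary}
\begin{proof}
Let $D=\pdisc(n,\TT_B)$. For some non-empty $P$, every $\chi\in\{-1,0,1\}^P$ with at least $|P|/8$ non-zero entries has discrepancy at least $D/6$. Otherwise six rounds of such colorings would give every set a partial coloring of discrepancy less than $D$.

Suppose the error is less than $D/120$. With probability at least $0.9$, all answers are off by less than $D/12$. Any database that fits the answers this well then differs from $X$ in fewer than $|P|/8$ points. So we can guess $X$ while misclassifying an expected fraction of at most $0.225$ of $P$. But for uniformly random $X$, privacy forces each point to be misclassified with probability at least $0.9/(1+e)>0.24$.
\end{proof}

For constant privacy parameters, this raises the exponent $d-1$ obtained in~\cite{Nik17} for generic polytopes to $d-1/2$, and it applies to all convex bodies.

\section{Preliminaries and Techniques}

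We write $X\lesssim Y$ if $X\le C_dY$, and $X\asymp Y$ if also $Y\lesssim X$. Unless stated otherwise, constants depend only on $d$. We set $[h]:=\{1,\dots,h\}$, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. We often use that an operator $A$ has norm at most $\|A\|_\HS/\sqrt r$ on the orthogonal complement of its top $\lfloor r\rfloor$ right singular vectors.

\subsection{Gaussian Width}

For a bounded set $K\subset\R^n$ let $w(K):=\E\sup_{y\in K}\langle g,y\rangle$, where $g$ is standard Gaussian. We need three standard facts~\cite[Chapter~3]{LT91}.
\begin{itemize}
\item[(W1)] If $K$ is finite and lies in the ball of radius $r$ around $0$, then $w(K)\le r\sqrt{2\log|K|}$.
\item[(W2)] If at least $m$ balls of radius $r$ are needed to cover $K$, then $w(K)\ge cr\sqrt{\log m}$ (Sudakov's inequality).
\item[(W3)] If $G$ is a centered Gaussian vector and $\E\langle G,y\rangle^2\ge\lambda^2\|y\|_2^2$ on a subspace containing $K$, then $\E\sup_{y\in K}\langle G,y\rangle\ge\lambda w(K)$.
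\end{itemize}

\subsection{Macbeath Regions}

For $z\in B$, the Macbeath region, translated to the origin, is $M_z:=(B-z)\cap(z-B)$. Its volume is continuous in $z$ and vanishes on the boundary of $B$. By convexity,
\begin{equation}\label{eq:shrink}
o\in B,\quad z\in ro+(1-r)B\quad\Longrightarrow\quad M_z\supseteq rM_o\qquad(0\le r\le1).
\end{equation}
If $o$ is the centroid of $B\subset\R^d$, then $o-B\subseteq d(B-o)$, so $\vol M_o\ge d^{-d}\vol B$. We write $K^\circ$ for the polar of $K$. For symmetric convex bodies in $\R^d$ or $\R^{d+1}$, John's theorem gives $\vol K\cdot\vol K^\circ\asymp1$.

For interior points $z,z'$, let $\|\cdot\|_z$ be the norm with unit ball $M_z$, and put
\[
\Delta(z,z'):=1+\max\{\|z'-z\|_z,\ \|z'-z\|_{z'}\}.
\]
If $r=\|z'-z\|_z>0$, then $z$ is a convex combination of $z'$ and $z-(z'-z)/r\in B$, with weight $1/(1+r)$ on $z'$. Hence
\begin{equation}\label{eq:harnack}
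f(z')\le\Delta(z,z')f(z)\qquad\text{for every concave }f\colon B\to[0,\infty).
\end{equation}

\subsection{Coloring Theorems}

The upper bounds rest on the following results.

\begin{lemma}[\cite{MWW93}; see {\cite[Chapter~5]{Mat10}}]\label{lm:mww}
If every $m$ sets of a set system on $n\ge 2$ points divide the points into at most $Cm^d$ classes, then its discrepancy is $O_{d,C}(n^{1/2-1/(2d)}\sqrt{\log n})$.
\end{lemma}

\begin{lemma}[\cite{LM15}]\label{lm:lm}
Let $a_j\in\R^n$ and $c_j\ge0$ satisfy $\sum_je^{-c_j^2/16}\le n/16$. Then some partial coloring $\chi$ satisfies $|\langle a_j,\chi\rangle|\le c_j\|a_j\|_2$ for all $j$.
\end{lemma}

\begin{lemma}[\cite{Ban12}]\label{lm:ban}
Let $v_1,\dots,v_n$ have Euclidean norm at most $1$, and let $K$ be a closed symmetric convex set of Gaussian measure at least $1-1/(2n)$. There are signs $\chi_i$ with $\sum_{i\le j}\chi_iv_i\in CK$ for all $j$, where $C$ is an absolute constant.
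\end{lemma}

\subsection{Techniques}

Suppose that $B$ has $N$ well separated Macbeath regions of volume $\delta$. Each one makes the Fourier transform of the cone over $B$ large on a set of volume $1/\delta$. This gives discrepancy of order $N$ for $N/\delta$ points. To gain a further factor $\beta$, we test against the exponential of $\beta$ times a Gaussian process on the space of homothets. The non-linear part of the exponential is large, but we only need its projection onto an $n$-dimensional space. That projection is controlled by the overlaps of $N$ convex sets in $\R^{d+1}$.

The closest earlier arguments are those for boxes~\cite{Lei26,Wen26} and for the Brownian sheet~\cite{BNU26}. They also obtain the last factor $\sqrt{\log n}$ from Gaussian estimates and counts of overlaps. Lemma~\ref{lm:tilt} below is a relative of Lei's normalized moment criterion, and our sampling of Fourier modes is the same as his. One difference is that our process is an auxiliary one, so we can choose its covariance to be non-negative and adapted to $B$.

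The test function is a Gaussian analogue of Hal\'asz's Riesz product~\cite{Hal81}, and we cancel its low-order terms as in Pisier's work on $K$-convexity~\cite{Pis89}. Macbeath regions are the basic tool for floating bodies~\cite{BL88}, where the number of flags also appears~\cite{Sch91}, and they were used for range searching lower bounds in~\cite{BCP93}. Beck~\cite{Bec88} related the Lebesgue-measure discrepancy of planar homothets to polygonal approximation.

\section{Upper Bounds}\label{sect:ub}

Every set in $\TT_B(P)$ is cut out by an open set of parameters $(x,t)$, as we see by slightly enlarging a homothet about an interior point. We may therefore perturb the homothets, and also $B$.

The upper bounds in Theorem~\ref{thm:curved} follow from Lemma~\ref{lm:mww}. Indeed, $m$ spheres divide $\R^d$ into $O_d(m^d)$ cells. In the plane we may take $B$ strictly convex. The boundaries of two distinct homothets then meet at most twice, so $m$ homothets create $O(m^2)$ cells.

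Now let $B$ be a polytope with $k$ flags. We use a decomposition in the style of Matou\v{s}ek~\cite{Mat99}. A \emph{cell} is a set $\{b:b_1\in I,\ f_j(b)\le c_j\text{ for }2\le j\le d\}$, where $I$ is an interval and the $f_j$ are linear forms. Outside finitely many hyperplanes, $1_B$ is a signed sum of indicators of at most $k$ cells. To see this, view each non-vertical facet $F$ as the graph of an affine function $g_F$ over a polytope $F'\subset\R^{d-1}$. Then
\[
1_B(b)=\sum_F\pm1_{F'}(b')\,1[b_d\le g_F(b')],
\]
with plus signs for upper facets and minus signs for lower facets. Now apply induction to each $F'$. Homothets of $B$ have the same decomposition, with the same forms $f_j$. If $d=2$, a generic point lies in at most two cells.

Let $|P|=n\ge2$ and $M:=(1+\lceil\log_2n\rceil)^{d-1}$. For each cell, order $P$ by each of $f_2,\dots,f_d$ and take the dyadic intervals of these orders. Call an intersection of $d-1$ such intervals, one from each order, a \emph{canonical set} of that cell. Every point lies in at most $kM$ canonical sets in total. Every set $\{p\in P:f_j(p)\le c_j,\ 2\le j\le d\}$ is a disjoint union of at most $M$ canonical sets.

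\begin{lemma}\label{lm:blocks}
For $0<\eps<1$ there is a subspace $W\subseteq\R^P$ of codimension at most $\eps n$ such that the orthogonal projection onto $W$ of $1_F$ has norm $O_{d,\eps}(kM\log k)$ for every $F\in\TT_B(P)$. If $d=2$, the norm is $O_\eps(kM)$.
\end{lemma}
\begin{proof}
Let $R=\lceil\log_2(2k/\eps)\rceil$. Order each canonical set by the first coordinate. For $0\le r\le R$, cut it into consecutive \emph{blocks of level $r$} with $2^rM$ points each, ignoring an incomplete last block. There are at most $\eps n/2$ blocks of level $R$. An interval of a canonical set is a disjoint union of blocks of level $R$, at most two blocks of each lower level, and at most $2M$ other points. Hence
\[
1_F=x_1+V^\intercal u+x_2 .
\]
Here $x_1$ is a combination of blocks of level $R$, the rows of $V$ are the indicators of the lower blocks, $\|u\|_2^2\le2RkM$, and $\|x_2\|_2\le k\sqrt{2M^2}$. Also $\|V\|_\HS^2\le RkMn$.

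Let $W$ be orthogonal to the blocks of level $R$ and to the top $\lfloor\eps n/2\rfloor$ right singular vectors of $V$. On $W$ the matrix $V$ has norm at most $\sqrt{2RkM/\eps}$, which proves the first bound. If $d=2$, the entries of $1_F-x_1$ have absolute value at most $2$, and at most $2^{R+1}kM^2$ of them are non-zero. This proves the second bound.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:poly}]
We may assume $k\le n=|P|$, since the discrepancy is at most $|P|$. The sets in $\TT_B(P)$ are determined by an arrangement of at most $nk$ hyperplanes in the space of parameters $(x,t)$, so there are $n^{O(d)}$ of them. Take $W$ from Lemma~\ref{lm:blocks} with $\eps=1/32$. Apply Lemma~\ref{lm:lm} to a basis of $W^\perp$ with $c_j=0$, and to the projections of the vectors $1_F$ with $c_j=C\sqrt{\log n}$. This gives the bounds on $\pdisc$.

For full colorings we follow~\cite{Nik17}. Let $v_p$ be the $0/1$ vector that lists the canonical sets containing $p$, so $\|v_p\|_2^2\le kM$. Each of the at most $k(n+1)^{d-1}$ sets $\{p:f_j(p)\le c_j,\ 2\le j\le d\}$ has indicator $p\mapsto\langle u,v_p\rangle$ for some $u$ with $\|u\|_2^2\le M$. The slabs $|\langle u,\cdot\rangle|\le C\sqrt{M\log n}$ intersect in a set of Gaussian measure at least $1-1/(2n)$. Apply Lemma~\ref{lm:ban} to the vectors $v_p/\sqrt{kM}$, ordered by the first coordinate of $p$. Every cell receives discrepancy $\lesssim M\sqrt{k\log n}$, and we sum over at most $k$ cells.
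\end{proof}

\section{A General Lower Bound}

In the first two lemmas, $P$ is a set of $n$ points, $D:=\pdisc(n,\FF)$, and
\[
K:=\Bigl\{y\in[-1,1]^P:\ \Bigl|\sum_{p\in F}y_p\Bigr|\le D\ \text{ for all }F\in\FF(P)\Bigr\}.
\]

\begin{lemma}\label{lm:width}
There are absolute constants $\eps_0,c_0,n_0>0$ such that, if $n\ge n_0$, then $w(K\cap W)\ge c_0n$ for every subspace $W$ of codimension at most $3\eps_0n$.
\end{lemma}
\begin{proof}
Let $S$ be a uniformly random subset of $P$, and let $y_S\in K$ be an optimal partial coloring of $S$, extended by zero. Fix $u\in\R^P$ and put $I=\{p:|u_p|\ge1/2\}$. Suppose that $|S|\ge n/2$ and $\|y_S-u\|_2\le\sqrt n/10$. Then $y_S$ and $u$ differ by $1/2$ or more in at most $n/25$ coordinates. So $|I|\ge n/5$ and $|I\setminus S|\le|I|/5$. By Hoeffding's inequality this has probability at most $e^{-n/30}$. As $|S|\ge n/2$ with probability at least $1/2$, covering $K$ takes at least $e^{n/30}/2$ balls of radius $\sqrt n/10$. By (W2), $w(K)\ge cn$.

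Let $\pi$ be the orthogonal projection onto $W^\perp$, and let $r=\dim W^\perp$. By the usual volume argument there is a set $\mathcal N\subseteq K$ of size at most $5^r$ with $\pi K\subseteq\pi\mathcal N+\frac12\pi K$. Then $K\subseteq\mathcal N+\frac12K+\frac52(K\cap W)$, and (W1) gives
\[
\tfrac12w(K)\le\sqrt{2nr\log5}+\tfrac52w(K\cap W).
\]
It remains to choose $\eps_0$ small enough.
\end{proof}

Next let $(F_s)_{s\in T}$ be a measurable family of sets from $\FF$, indexed by $T\subseteq\R^{d+1}$. Let $\tau$ be a probability measure on $T$, and define $A\colon\R^P\to L_2(\tau)$ by $Ay(s):=\sum_{p\in F_s\cap P}y_p$.

\begin{lemma}\label{lm:tilt}
Let $n$ and $W$ be as in Lemma~\ref{lm:width}. Let $\rho\colon\R^{d+1}\to[0,1]$ be continuous and positive definite, with $\rho(0)=1$. Suppose that
\[
\iint Ay(s)\,Ay(s')\,\rho(s-s')\,d\tau(s)\,d\tau(s')\ge\lambda^2\|y\|_2^2\qquad\text{for all }y\in W,
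\]
and that $\|Ay\|_{L_2(\tau)}\le\sigma$ for all $y\in K\cap W$. Then, for every $\beta>0$ and integer $q\ge2$,
\[
\beta\lambda n\le C_q\Bigl(D+\sigma\Bigl(n\iint(\beta^2\rho)^{2q}e^{2\beta^2\rho}\,d\tau\,d\tau\Bigr)^{1/4}\Bigr),
\]
where $\rho$ stands for $\rho(s-s')$. We may always take $\sigma=D$.
\end{lemma}
\begin{proof}
Let $X$ be a measurable centered Gaussian process with covariance $\rho(s-s')$. Inner products are taken in $L_2(\tau)$. By (W3) and Lemma~\ref{lm:width},
\begin{equation}\label{eq:linear}
\E\sup_{y\in K\cap W}\langle Ay,\beta X\rangle\ge c_0\beta\lambda n .
\end{equation}
Solving a Vandermonde system, choose $\gamma_0,\dots,\gamma_{q-1}$ so that $a_j:=\sum_r\gamma_r(r/q)^j$ equals $1$ for $j=1$ and vanishes for all other $j\in\{0,\dots,q-1\}$. Put
\[
Z:=\sum_{r=0}^{q-1}\gamma_r\exp\Bigl(\frac{r\beta}{q}X-\frac{r^2\beta^2}{2q^2}\Bigr)=\beta X+Y,\qquad Y=\sum_{j\ge q}\frac{a_j\beta^j}{j!}\mathrm{He}_j(X),
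\]
where the $\mathrm{He}_j$ are the Hermite polynomials. Each exponential is positive with mean $1$. So $\E\|Z\|_{L_1(\tau)}\le C_q$, and $\E\sup_{y\in K}\langle Ay,Z\rangle\le C_qD$.

Since $|a_j|\le C_q$, the covariance $\Gamma$ of $Y$ satisfies
\[
0\le\Gamma=\sum_{j\ge q}\frac{a_j^2(\beta^2\rho)^j}{j!}\le C_q^2(\beta^2\rho)^qe^{\beta^2\rho}.
\]
Let $\Pi$ be the orthogonal projection onto the range of $A$, and view $\Gamma$ as an integral operator on $L_2(\tau)$. As $\Pi$ has rank at most $n$,
\[
\E\|\Pi Y\|_{L_2(\tau)}^2=\operatorname{tr}(\Pi\Gamma)\le\sqrt n\,\|\Gamma\|_\HS .
\]
Hence $\E\sup_{y\in K\cap W}|\langle Ay,Y\rangle|\le\sigma(n\|\Gamma\|_\HS^2)^{1/4}$. Substituting $\beta X=Z-Y$ in~\eqref{eq:linear} finishes the proof.
\end{proof}

We now construct $\rho$ from the geometry of $B$. Fix $\Lambda:=16d$ and a small constant $\delta_0=\delta_0(d)>0$.

\begin{definition}
A convex body $B$ is in \emph{standard position} if $0\in B\subset\{b:b_d\ge0\}$ and $B\cap\{b:b_d\le1\}\subseteq[-2,2]^d$. For $\delta\le\delta_0$, a \emph{$\delta$-system} in such a body is a family of interior points $z_1,\dots,z_N$ with last coordinate at most $1$, such that $\delta\le\vol M_{z_j}\le2\delta$ for all $j$ and $\Delta(z_i,z_j)\ge\Lambda$ for $i\ne j$.
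\end{definition}

We identify $(\xi,\omega)\in\R^{d+1}$ with the affine function $\ell(b)=\omega-\langle\xi,b\rangle$. Let $\LL$ be the cone of affine functions that are non-negative on $B$. Given a $\delta$-system, define
\begin{align*}
R_j&:=\{(x,t)\in\R^{d+1}:|t|\le1,\ x+tz_j\in M_{z_j}\},\\
L_j&:=\{\ell\in\LL:\ell(z_j)\le1\},\\
Q_j&:=\tfrac12(B-z_j)^\circ .
\end{align*}
We call $R_j$ a \emph{plate}. It is a symmetric convex body with $\vol R_j\asymp\delta$. Let $m(s)$ be the number of plates containing $s\in\R^{d+1}$. Note that
\begin{equation}\label{eq:fiber}
\xi\in Q_j,\quad\tfrac12\le\omega-\langle\xi,z_j\rangle\le1\quad\Longrightarrow\quad(\xi,\omega)\in L_j .
\end{equation}

\begin{lemma}\label{lm:geom}
Every $\delta$-system has the following properties.
\begin{enumerate}
\item For $J\subseteq[N]$, both $\bigcup_{j\in J}Q_j$ and $\bigcup_{j\in J}L_j$ have volume $\gtrsim|J|/\delta$.
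\item If $\ell\in\LL$ and $s\in R_j$, then $|\langle\ell,s\rangle|\le2\ell(z_j)$. Hence $L_j\subseteq2R_j^\circ$ and $\vol L_j\lesssim1/\delta$.
\item $\vol(R_i\cap R_j)\lesssim\delta/\Delta(z_i,z_j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\xi_j$ be the centroid of $Q_j$. The body $M_{z_j}^\circ$ is the convex hull of $2Q_j$ and $-2Q_j$, so $M_{z_j}^\circ\subseteq2(Q_j-Q_j)\subseteq2(d+1)(Q_j-\xi_j)$. Put $Q_j':=\xi_j+M_{z_j}^\circ/(4d+4)$. This is a subset of $Q_j$ of volume $\gtrsim1/\delta$. For $\xi\in Q_j'$ we have $\xi+M_{z_j}^\circ/(4d+4)\subseteq Q_j$, that is,
\[
\langle\xi,b-z_j\rangle+\frac{\|b-z_j\|_{z_j}}{4d+4}\le\frac12\qquad\text{for all }b\in B.
\]
If $\xi\in Q_i'\cap Q_j'$, we add this inequality at $b=z_i$ to the one with $i$ and $j$ exchanged, and get $\Delta(z_i,z_j)\le4d+5<\Lambda$. So the sets $Q_j'$ are disjoint. The claim about the $L_j$ follows by~\eqref{eq:fiber}.

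(2) For $s=(x,t)$ we have $\langle\ell,s\rangle=\langle\xi,x+tz_j\rangle+t\ell(z_j)$. The first term is at most $\ell(z_j)$ in absolute value, because $\ell\ge0$ at both points $z_j\pm(x+tz_j)$.

(3) We may assume that $r:=\Delta(z_i,z_j)-1=\|z_i-z_j\|_{z_i}\ge1$. Choose $\xi\in M_{z_i}^\circ$ with $\langle\xi,z_i-z_j\rangle=r$. The linear form $(x,t)\mapsto\langle\xi,x+tz_i\rangle$ has absolute value at most $1$ on $R_i$, and it equals $r$ at $(-z_j,1)\in R_j$. The central level set of this form is its largest section of $R_j$, and $R_j$ contains a double cone over that section. So the slab where the form is at most $1$ in absolute value contains at most a fraction $(d+1)/r$ of $R_j$.
\end{proof}

All our lower bounds come from the next inequality.

\begin{lemma}\label{lm:main}
Suppose that $B$ has a $\delta$-system of $N$ points, and let $D=\pdisc(\lfloor N/\delta\rfloor,\TT_B)$. For every $\beta>0$ and integer $q\ge2$,
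\[
\beta N\le C_{d,q}\bigl(D+\sigma\Theta^{1/4}\bigr),\qquad
\Theta:=\frac N\delta\int_{\R^{d+1}}\Bigl(\frac{\beta^2m(s)}{N}\Bigr)^{2q}e^{2\beta^2m(s)/N}\,ds,
\]
where $\sigma=D$. If $d=2$ and $B'\subseteq B$ is a convex polygon with $k$ vertices, the inequality also holds with
\begin{equation}\label{eq:sigma}
\sigma=k\log(N/\delta)+\sqrt{N\vol(B\setminus B')/\delta}.
\end{equation}
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lm:tilt} to a set $P$ of $n=\lfloor cN/\delta\rfloor$ points in $[0,1]^d$, where $c$ is small. We have $n\ge n_0$ if $\delta_0$ is small enough, and $\pdisc(n,\TT_B)\le D$.

\emph{The measure.} Let $T$ be the set of $s=(x,t)$, $t>0$, for which $F_s:=x+tB$ meets $[0,1]^d$. Let $\psi(x,t):=e^{x_d-t}$ on $T$ and $\psi:=0$ elsewhere. A point of $T$ has $x=p-tb$ with $p\in[0,1]^d$ and $b\in B$, and then $\psi=e^{p_d-t(1+b_d)}$. Standard position and convexity give $\|b\|_\infty\le2(1+b_d)$, so $\psi\lesssim e^{-(\|x\|_\infty+t)/3}$. Also $T\supseteq[0,1]^d\times(0,\infty)$. Thus $\int\psi\asymp1$, and the probability measure $\tau$ proportional to $\psi$ has density $\lesssim1$.

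\emph{The kernel.} Let $\alpha=1/(8d+10)$ and
\[
\rho:=\frac1N\sum_{j=1}^N\frac{1_{\alpha R_j}*1_{\alpha R_j}}{\vol(\alpha R_j)} .
\]
This function is continuous and positive definite, $\rho(0)=1$, and $0\le\rho\le m/N$. So the integral in Lemma~\ref{lm:tilt}, multiplied by $n$, is $\lesssim\Theta$.

\emph{Fourier estimates.} We use the convention $\hat f(\ell)=\int f(s)e^{\ii\langle\ell,s\rangle}ds$. Substituting $x=p-tb$ and integrating over $t$, we find for $\ell=(\xi,\omega)$ that
\[
\widehat{\psi Ay}(\ell)=d!\,G(\ell)\sum_{p\in P}y_pe^{p_d}e^{\ii\langle\xi,p\rangle},\qquad
G(\ell):=\int_B\frac{db}{(1+b_d-\ii\ell(b))^{d+1}} .
\]
Let $\ell_0=(\xi_0,\omega_0)$ be the function $\ell_0(b)=2(d+1)(1+b_d)$, and suppose that $\ell\in\ell_0+L_j$. Then $\ell\ge\ell_0$ on $B$ and $\ell(z_j)\le4d+5$.

By the first of these inequalities, the arguments of the integrand of $G$ lie in an interval of length $1/2$. By the second, $\ell\le8d+10$ on $z_j+M_{z_j}$, so the integrand has modulus $\gtrsim1$ there. Hence $|G(\ell)|\gtrsim\delta$. Moreover, $|\langle\ell,s\rangle|\le1$ on $\alpha R_j$ by Lemma~\ref{lm:geom}(2), so $\hat\rho(\ell)\gtrsim\delta/N$.

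Put $\Xi:=\xi_0+\bigcup_jQ_j$. Since $\hat\rho\ge0$ everywhere, Plancherel's theorem and~\eqref{eq:fiber} give
\begin{equation}\label{eq:planch}
\iint Ay(s)Ay(s')\rho(s-s')\,d\tau\,d\tau\gtrsim\frac{\delta^3}{N}\int_\Xi\Bigl|\sum_p\tilde y_pe^{\ii\langle\xi,p\rangle}\Bigr|^2d\xi=\frac{\delta^3}{N}\,\tilde y^\intercal H\tilde y,
\end{equation}
where $\tilde y_p=e^{p_d}y_p$ and $H_{pp'}=\int_\Xi\cos\langle\xi,p-p'\rangle\,d\xi$.

\emph{The points.} Let $v=\vol\Xi$, so that $v\gtrsim N/\delta$ by Lemma~\ref{lm:geom}(1). Choose the points independently and uniformly. The diagonal entries of $H$ equal $v$. The difference of two points has density at most $1$, so $\E H_{pp'}^2\le(2\pi)^dv$ for $p\ne p'$, again by Plancherel. Fix distinct points with $\|H-vI\|_\HS^2\le(2\pi)^dn^2v$. Then at most $4(2\pi)^dn^2/v\le\eps_0n$ eigenvalues of $H$ are smaller than $v/2$, provided that $c$ is small.

As $\|\tilde y\|_2\ge\|y\|_2$, the right-hand side of~\eqref{eq:planch} is $\gtrsim\delta^2\|y\|_2^2$ on a subspace of codimension at most $\eps_0n$. Lemma~\ref{lm:tilt} applies with $\lambda\gtrsim\delta$, and $\lambda n\gtrsim N$. This proves the first claim.

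\emph{The planar bound.} Write $A=A'+A''$, where $A'$ sums over $x+tB'$ and $A''$ over $x+t(B\setminus B')$. By Lemma~\ref{lm:blocks}, the restriction of $A'$ to a subspace of codimension at most $\eps_0n$ has Hilbert--Schmidt norm $\lesssim k\log n$. The substitution $x=p-tb$ shows that each $p$ lies in $x+t(B\setminus B')$ with $\tau$-probability $\lesssim\vol(B\setminus B')$. So $\|A''\|_\HS^2\lesssim n\vol(B\setminus B')$.

After removing at most $\eps_0n$ further dimensions, $A$ therefore has norm $\lesssim\sigma/\sqrt n$, with $\sigma$ as in~\eqref{eq:sigma}. Every $y\in K$ has $\|y\|_2\le\sqrt n$. We apply Lemma~\ref{lm:tilt} on the intersection of this subspace with the previous one, which has codimension at most $3\eps_0n$.
\end{proof}

\section{Lower Bound for Curved Bodies}

The plates of any $\delta$-system overlap little enough to allow $\beta^2\asymp\log N$.

\begin{theorem}\label{thm:general}
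If $B$ has a $\delta$-system of $N$ points, then $\pdisc(\lfloor N/\delta\rfloor,\TT_B)\gtrsim N\sqrt{\log N}$.
\end{theorem}

\begin{lemma}\label{lm:count}
A symmetric convex body $U\subset\R^{d+1}$ is contained in $\lesssim(\delta/\vol U)^{d/(d+1)}$ plates.
\end{lemma}
\begin{proof}
Let $J=\{j:U\subseteq R_j\}$ and $V:=\LL\cap2U^\circ$. Then $V$ is a convex body with $\vol V\lesssim1/\vol U$, and it contains $L_j$ for all $j\in J$ by Lemma~\ref{lm:geom}(2). Let $o$ be the centroid of $V$, and let $0<\theta<1$.

For $\ell\in\theta o+(1-\theta)V$, the set $V\cap(2\ell-V)$ has volume $\gtrsim\theta^{d+1}\vol V$ by~\eqref{eq:shrink}. For $\ell\in L_j$, the same set is contained in $2L_j$, so it has volume $\lesssim1/\delta$. Take $\theta=C(\delta\vol V)^{-1/(d+1)}$ with $C$ large. If $\theta<1$, then no $L_j$ meets $\theta o+(1-\theta)V$, and therefore
\[
\vol\bigcup_{j\in J}L_j\le(d+1)\theta\vol V .
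\]
This bound is trivial if $\theta\ge1$. Lemma~\ref{lm:geom}(1) now gives $|J|\lesssim(\delta\vol V)^{d/(d+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $q=3(d+1)$. Choose $2q$ plates independently and uniformly at random, and let $S$ be their intersection. Then $\int(m/N)^{2q}=\E\vol S$.

Among the chosen plates there are $d+1$ whose intersection is contained in $(d+1)S$. To find them, pick $d+1$ vectors of largest absolute determinant from the union of the polars of the chosen plates. By Cramer's rule, every vector in this union is a combination of them with coefficients in $[-1,1]$. So we may take plates whose polars contain these $d+1$ vectors.

Suppose that $\vol S\ge\delta N^{-1-1/(2d)}$. Shrinking the intersection of the $d+1$ plates by the factor $d+1$ gives a body $U$ with $\vol U\gtrsim\delta N^{-1-1/(2d)}$, and $U$ lies in each of the other $5(d+1)$ plates. By Lemma~\ref{lm:count}, a random plate contains a given such $U$ with probability $\lesssim N^{-1/(2d+2)}$. Take a union bound over the $\binom{2q}{d+1}$ possible positions of the $d+1$ plates, conditioning in each case on those plates. It shows that our supposition has probability $\lesssim N^{-5/2}$. Since always $\vol S\lesssim\delta$, we conclude that
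\[
\int(m/N)^{2q}\lesssim\delta N^{-1-1/(2d)} .
\]
For $\beta^2=(\log N)/(8d)$ this gives $\Theta\lesssim\beta^{4q}N^{-1/(4d)}\lesssim1$. Apply Lemma~\ref{lm:main} with $\sigma=D$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:curved}]
Let $U=\{b:b_d\ge\|b'\|_2^2\}$, and let $\eta>0$ be small. The Macbeath region of $U$ at $z_a:=(a,\|a\|_2^2+\eta)$ is
\[
\{(x',x_d):|x_d-2\langle a,x'\rangle|\le\eta-\|x'\|_2^2\}.
\]
Its volume is a constant multiple of $\eta^{(d+1)/2}$, and $\Delta(z_a,z_{a'})\ge1+\|a-a'\|_2/\sqrt\eta$. Let $a$ range over the points of $\Lambda\sqrt\eta\,\mathbb Z^{d-1}$ with norm at most $1/2$. There are $N\asymp\eta^{-(d-1)/2}$ of them.

Put $B$ in the form given in the definition of positive curvature, and apply the map $(b',b_d)\mapsto(rb',r^2b_d)$. As $r\to\infty$, the part of the image with $b_d\le1$ converges to the corresponding part of $U$. The last coordinate of each $z_a$ is less than $1/2$, so its Macbeath region depends only on this part, and it converges as well. For large $r$ the image is thus in standard position, and the $z_a$ form a $\delta$-system with $\delta\asymp\eta^{(d+1)/2}$.

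We have $N/\delta\asymp\eta^{-d}$. For large $n$, choose $\eta\asymp n^{-1/d}$ so that $N/\delta\le n$, and apply Theorem~\ref{thm:general}. For bounded $n$ the claim follows from $\pdisc\ge1$.
\end{proof}

\section{Lower Bound for an Arbitrary Convex Body}

If $N$ is only polylogarithmic in $n$, we need more structure to reach $\beta^2\asymp\log n$. By John's theorem we may assume in this section that $B$ is in standard position, lies in $\{b:b_d\le1\}$, and has volume $\asymp1$.

\begin{definition}
For $k\le2^h$, a \emph{$(k,h)$-grid} is a $\delta$-system $(z_{u,a})$ indexed by $(u,a)\in[k]\times[h]^{d-1}$ such that
\[
\Delta(z_{u,a},z_{u,a'})\ge\Lambda^{\|a-a'\|_\infty},\qquad\Delta(z_{u,a},z_{u',a'})\ge\Lambda^h\quad\text{for }u\ne u'.
\]
\end{definition}

\begin{lemma}\label{lm:grid}
Suppose that $B$ has a $(k,h)$-grid, and let $N=kh^{d-1}$. If $d=2$, suppose also that the quantity~\eqref{eq:sigma} is at most $C_1k^{3/2}h$ for some polygon $B'\subseteq B$. Then
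\[
\pdisc(\lfloor N/\delta\rfloor,\TT_B)\ge c\,kh^{d-1/2},
\]
where $c>0$ depends only on $d$ and $C_1$.
\end{lemma}
\begin{proof}
Let $\beta^2\le h/8$, and choose $s$ uniformly in one plate $R_{u,a}$. By Lemma~\ref{lm:geom}(3), $s$ lies in a plate with a different first index with probability $\lesssim N\Lambda^{-h}$.

Otherwise let $r$ be the largest value of $\|a-a'\|_\infty$ with $s\in R_{u,a'}$. Each value of $r$ has probability $\lesssim(2r+1)^{d-1}\Lambda^{-r}$. Moreover $m(s)\le(2r+1)^{d-1}$, and since $m(s)\le N$ this implies $m(s)/N\le(2r+1)/h$. Using $N\le2^hh^{d-1}$ and $\Lambda\ge32$, we get
\[
\E\,m(s)^3e^{2\beta^2m(s)/N}\lesssim N^4e^{h/4}\Lambda^{-h}+\sum_{r\ge0}(2r+1)^{4(d-1)}e^{r/2}\Lambda^{-r}\lesssim1 .
\]
Summing over the plates gives $\int m^4e^{2\beta^2m/N}\lesssim N\delta$. For $q=2$ we therefore have $\Theta\lesssim\beta^8/N^2$, and Lemma~\ref{lm:main} becomes
\[
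\beta N\lesssim D+\sigma\beta^2/\sqrt N .
\]
If $d\ge3$, then $\sqrt N\ge h$, and we take $\beta^2=h/8$ and $\sigma=D$. If $d=2$, the last term is at most $C_1\beta N\cdot\beta/\sqrt h$. It is absorbed by the left-hand side when $\beta$ is a small constant multiple of $\sqrt h$.
\end{proof}

In a polytope, each flag contributes one value of the index $u$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:poly}]
Let $h$ be large in terms of $B$. Fix a flag $F_0\subset\dots\subset F_{d-1}$, put $F_d=B$, and let $o_i$ be the centroid of $F_i$. For $a\in[h]^{d-1}$ consider the point $z=\sum_{i=0}^d\lambda_io_i$, where
\[
\lambda_i=\Lambda^{-4ih-2a_i}\ \ (1\le i<d),\qquad0\le\lambda_d\le\Lambda^{-4dh},\qquad\lambda_0=1-\sum_{i\ge1}\lambda_i .
\]
For $\lambda_d=0$ it lies on the boundary of $B$. For $\lambda_d=\Lambda^{-4dh}$, \eqref{eq:shrink} gives $\vol M_z\ge\delta:=\Lambda^{-4d^2h}\vol M_{o_d}$. We choose $\lambda_d$ so that $\vol M_z=\delta$.

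For $i\in[d]$, let $\ell_i\in\LL$ vanish on $B$ exactly at $F_{i-1}$, with $\ell_i(o_i)=1$. For large $h$ we have $\lambda_i\le\ell_i(z)\le2\lambda_i$. By~\eqref{eq:harnack}, two points that come from the same flag satisfy $\Delta\ge\Lambda^{\|a-a'\|_\infty}$.

Let $z'$ come from another flag, with $F'_{i-1}\ne F_{i-1}$. Then $\ell_i(o'_{i-1})>0$, so $\ell_i(z')\ge c_B\Lambda^{-(4i-2)h}$, whereas $\ell_i(z)\le2\Lambda^{-4ih}$. Hence $\Delta(z,z')\ge\Lambda^h$ for large $h$.

We have built a $(\flag(B),h)$-grid with $N/\delta\le e^{Ch}$. Take $h=\lfloor(\log n)/C\rfloor$ and apply Lemma~\ref{lm:grid}, with $B'=B$ if $d=2$.
\end{proof}

For a general body we use caps in place of flags. A \emph{cap} is a set $\{b\in B:f(b)\le1\}$, where $f$ is affine, $\min_Bf=0$ and $\max_Bf\ge1$. Let $\kappa(v)$ be the largest number of caps of volume $v$ with disjoint interiors.

\begin{lemma}\label{lm:caps}
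If $k\le\min\{\kappa(v),2^h\}$ and $\delta:=\Lambda^{-2d^2h}v\le\delta_0$, then $B$ has a $(k,h)$-grid with this value of $\delta$.
\end{lemma}
\begin{proof}
Take $k$ caps of volume $v$ with disjoint interiors, and consider one of them, $S=\{b\in B:f(b)\le1\}$. At points with $f\le1/2$ the Macbeath regions of $S$ and $B$ coincide, so we may work in $S$. Choose volume-preserving affine coordinates with $b_1=f(b)$. Let $S_i$ be the projection of $S$ onto the first $i$ coordinates. The fibers of $S_i$ over $S_{i-1}$ are intervals $[\phi_i,\psi_i]$, where $\phi_i$ is convex and $\psi_i$ is concave. In particular $S_1=[0,1]$.

For $a\in[h]^{d-1}$, define the coordinates of a point $z$ successively by $z_i=\phi_i+\lambda_i(\psi_i-\phi_i)$, where
\[
\lambda_1=\Lambda^{-h-2a_1},\qquad\lambda_i=\Lambda^{-2a_i}\ \ (1<i<d),\qquad0\le\lambda_d\le\tfrac12 .
\]
Let $o$ be the centroid of $S$, and put $r_i=\lambda_1\cdots\lambda_i$. We claim that $(z_1,\dots,z_i)\in r_i(o_1,\dots,o_i)+(1-r_i)S_i$. Indeed, by the claim for $i-1$, the fiber over $(z_1,\dots,z_{i-1})$ contains a point of $r_{i-1}(o_1,\dots,o_i)+(1-r_{i-1})S_i$. Since $\lambda_i\le1/2$, the point $(z_1,\dots,z_i)$ is a convex combination of that point, with weight at least $\lambda_i$, and an endpoint of the fiber.

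For $\lambda_d=1/2$, the claim and~\eqref{eq:shrink} give $\vol M_z\ge(r_d/d)^dv\ge\delta$. For $\lambda_d=0$ the volume is zero. We choose $\lambda_d$ so that $\vol M_z=\delta$.

The number $\lambda_i$ is the quotient of the values at $z$ of $b_i-\phi_i$ and $\psi_i-\phi_i$, two non-negative concave functions on $S$. By~\eqref{eq:harnack}, two of our points in $S$ therefore satisfy $\Delta^2\ge\Lambda^{2\|a-a'\|_\infty}$. If $z'$ is constructed in another cap, then $f(z')\ge1$ and $f(z)\le\Lambda^{-h}$, so $\Delta(z,z')\ge\Lambda^h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $H=\lfloor c\log n\rfloor$ with $c$ small. We may assume that $H$ is large, since $\pdisc\ge1$. Put
\[
v_0=2^{-H}\vol B,\qquad k_0=\min\{\kappa(v_0),\lfloor H^{1/4}\rfloor\}\ge1 .
\]
We will show that
\begin{equation}\label{eq:goal}
\pdisc(n,\TT_B)\gtrsim k_0H^{d-1/2}.
\end{equation}
This implies both assertions. Indeed, a body that is not a polytope has infinitely many extreme points, and each lies in caps of arbitrarily small diameter. For such a body $\kappa(v)\to\infty$ as $v\to0$, so $k_0\to\infty$.

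Every grid below has $N/\delta\le e^{CH}$, which is at most $n$ if $c$ is small. For $d\ge3$, \eqref{eq:goal} follows from Lemmas~\ref{lm:caps} and~\ref{lm:grid}, applied with $k=k_0$ and $h=H$.

For $d=2$ we must find a scale at which $B$ is also close to a polygon with few vertices. Let $I=\lceil\frac14\log_2H\rceil$, and for $0\le i\le I$ define
\[
h_i=\lfloor2^{-i}H\rfloor,\qquad k_i=8^ik_0,\qquad v_{i+1}=\Lambda^{-8h_i}v_i .
\]
Then $k_i\le8H\le2^{h_i}$ and $v_{i+1}\ge\Lambda^{-16H}v_0$. Let $i\le I$ be the largest index with $\kappa(v_i)\ge k_i$. By Lemma~\ref{lm:caps} there is a $(k_i,h_i)$-grid with $\delta=v_{i+1}$ and $N=k_ih_i$. If $i=I$, then $N\ge4^Ik_0H/2\ge k_0H^{3/2}/2$, and~\eqref{eq:goal} follows from Theorem~\ref{thm:general}.

If $i<I$, then $\kappa(\delta)<8k_i$. Walk once around the boundary of $B$, cutting off caps of area $\delta$ by consecutive chords, and close the polygon as soon as the last chord would cut off area at most $\delta$. The caps have disjoint interiors. So we obtain a polygon $B'\subseteq B$ with at most $8k_i$ vertices and $\vol(B\setminus B')\le8k_i\delta$. For this polygon the quantity~\eqref{eq:sigma} is
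\[
\lesssim k_iH+\sqrt{Nk_i}\lesssim k_iH\lesssim k_i^{3/2}h_i ,
\]
where the last step uses $\sqrt{k_i}\ge2^i$. Lemma~\ref{lm:grid} now gives
\[
\pdisc(n,\TT_B)\gtrsim k_ih_i^{3/2}\gtrsim8^i2^{-3i/2}k_0H^{3/2}\ge k_0H^{3/2}.\qedhere
\]
\end{proof}

\end{document}
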